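\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\def\bbA{\mathbb{A}}\def\bbF{\mathbb{F}}\def\bbG{\mathbb{G}}\def\bbP{\mathbb{P}}
\def\bbQ{\mathbb{Q}}\def\bbZ{\mathbb{Z}}\def\bfA{\mathbf{A}}
\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cR{\mathcal{R}}\def\cU{\mathcal{U}}\def\cX{\mathcal{X}}
\def\fc{\mathfrak{c}}\def\fM{\mathfrak{M}}\def\fN{\mathfrak{N}}\def\fp{\mathfrak{p}}
\def\oX{\overline{X}}\def\tX{\widetilde{\mathcal{X}}}\def\tA{\widetilde{A}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\ind}{ind}
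\def\red{\mathrm{red}}\def\sss{\mathrm{ss}}

\newtheorem{num}[subsubsection]{$\!\!$}
\newenvironment{Pt}{\begin{num}\rm}{\end{num}}
\newenvironment{Def}{\begin{num}{\bf Definition.}}{\end{num}}
\newenvironment{Lem}{\begin{num}{\bf Lemma.}}{\end{num}}
\newenvironment{Prop}{\begin{num}{\bf Proposition.}}{\end{num}}
\newenvironment{Th}{\begin{num}{\bf Theorem.}}{\end{num}}
\newenvironment{Cor}{\begin{num}{\bf Corollary.}}{\end{num}}

\title{\textbf{A moduli space of semisimple Langlands parameters for $GL_n(F)$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be any finite extension of $\bbQ_p$ and let $n\geq 1$. We construct a moduli space for the semisimple $n$-dimensional representations of ${\rm Gal}(\overline F/F)$, $p$-adic and mod $p$ together. It is a locally compact Hausdorff quotient of the Berkovich space of the Emerton-Gee stack. Its mod $p$ part is compact. For $GL_2(\bbQ_p)$ and fixed determinant, this part is the analytification of the chain of projective lines over which P\'epin and Schmidt interpolate the semisimple mod $p$ Langlands correspondence. In general we determine its points by a semistable reduction theorem: an \'etale $(\varphi,\Gamma)$-module over a valued field of characteristic $p$ has potentially good reduction if and only if it is semistable of slope zero. We deduce, with no genericity assumption, that the mod $p$ Hecke algebra of a non-Steinberg Serre weight is the ring of functions on the normalization of the corresponding component of the stack.
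\end{abstract}

\tableofcontents

\section*{Introduction}

Let $F$ be a finite extension of $\bbQ_p$, with ring of integers $o_F$, uniformizer $\pi$, residue field $\bbF_{p^f}$ and absolute Galois group $G_F$. Set $k:=\overline{\bbF}_p$ and $W:=W(k)$. Let $\cX_n$ be the Emerton-Gee stack of \'etale $(\varphi,\Gamma)$-modules of rank $n$ for $F$, taken over $W$, cf. \cite{EG}. Its $k$-points are the continuous representations $G_F\to GL_n(k)$.

For $n=2$, $F=\bbQ_p$ and $p\geq 5$, the semisimple representations with a fixed determinant are the $k$-points of a chain of projective lines $X_\zeta$. In \cite{PS}, P\'epin and Schmidt map the space of mod $p$ Satake parameters onto $X_\zeta$ by a quasi-finite morphism $L_\zeta$, and so put Breuil's semisimple correspondence in families. The same curve underlies the categorical correspondence of Dotto, Emerton and Gee \cite{DEG}. The obstacle to going further, as pointed out in \cite{PS}, is the lack of a space playing the role of $X_\zeta$; see also \cite{EGs} for the question of a moduli space for $\cX_n$. For $n=2$ and any $F$, P\'epin and Schmidt have since arranged the semisimple representations into explicit chains of lines, cf. the accounts in \cite{Sch,Dup}. For general $n$ one has the pseudodeformation spaces of \cite{Che,WE}, which treat one residual representation at a time.

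\vskip5pt

In this article we construct such a space for all $n$, $F$ and $p$, as a quotient of the stack itself. What we generalize is the Berkovich space $X_\zeta^{\rm an}$ rather than the curve $X_\zeta$.

Namely, let $\kappa$ run through the complete algebraically closed valued fields over $W$, of characteristic $0$ or $p$. The \'etale $(\varphi,\Gamma)$-modules with coefficients in the valuation ring $\cO_\kappa$, taken up to isogeny, form an abelian category. We let $X_n$ be the set of semisimple objects of rank $n$ in these categories, up to extension of $\kappa$. It is a quotient of the Berkovich space of any smooth chart of $\cX_n$, and this gives it a topology. Let $\oX_n\subset X_n$ be the part which comes from the reduced stack $\cX_{n,\red}$. Our main result is as follows (cf. \ref{main} and \ref{chain}).

\vskip5pt

{\bf Theorem A.} {\it The space $X_n$ is locally compact and Hausdorff, and it is the largest Hausdorff quotient of the space of isogeny classes. The subspace $\oX_n$ is compact, and its points defined over $k$ are the semisimple representations $G_F\to GL_n(k)$. For $n=2$, $F=\bbQ_p$ and $p\geq5$, the part of $\oX_2$ with fixed determinant is homeomorphic to $X_\zeta^{\rm an}$.}

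\vskip5pt

To describe all the points of $\oX_n$, one has to know which $(\varphi,\Gamma)$-modules $D$ over a valued field $\kappa$ of characteristic $p$ extend to $\cO_\kappa$. The determinant of $D$ is a character of $F^\times$; let $t(D)\in\kappa^\times$ be its value at $\pi$. We prove the following valuative criterion (cf. \ref{reduction} and \ref{points}).

\vskip5pt

{\bf Theorem B.} {\it A morphism $D:\Spec\kappa\to\cX_n$ extends to $\Spec\cO_\kappa$ if and only if $|t(D)|=1$ and $|t(E)|\leq 1$ for every subobject $E\subset D$. The points of $\oX_n$ are the objects which are polystable for this stability condition.}

\vskip5pt

The case $n=2$ shows what is special about $\bbQ_p$. Consider extensions of a character with parameter $t^{-1}$ by a character with parameter $t$. For $0<|t|<1$ the non-split extensions are stable, and they form a projective space of dimension $[F:\bbQ_p]-1$. For $|t|=1$ all extensions define one and the same point. Thus projective spaces are contracted along the locus $|t|=1$, which is not algebraic, and the contraction is trivial exactly when $F=\bbQ_p$. Accordingly, we treat $X_n$ as a topological space and do not claim that it is an analytic space.

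\vskip5pt

Theorem B also relates $\oX_n$ to Satake parameters. The irreducible components $\cX^\sigma$ of $\cX_{n,\red}$ are indexed by the Serre weights $\sigma$. Let $\tX^\sigma$ be the normalization of $\cX^\sigma$ and let $\cH(\sigma)$ be the mod $p$ spherical Hecke algebra of $\sigma$. We obtain (cf. \ref{satake}):

\vskip5pt

{\bf Theorem C.} {\it For every $\sigma$ there is a natural integral ring homomorphism $\cH(\sigma)\to\cO(\tX^\sigma)$. It is an isomorphism whenever $\sigma$ is non-Steinberg.}

\vskip5pt

Lee \cite{Lee} constructed an injection $\cO(\cX^\sigma)\hookrightarrow\cH(\sigma)$ for non-Steinberg $\sigma$, and proved that it is bijective when $\sigma$ is sufficiently generic; see also \cite{GKKSW} for $n=2$ and $F$ unramified. From Theorem C we get a closed correspondence between semisimple Langlands parameters and Satake parameters for $GL_n(F)$, which is surjective with finite fibres over $\oX_n$ and generalizes the graph of $L_\zeta$. See \ref{corr} for the statement. We do not attach smooth representations of $GL_n(F)$ to these parameters.

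\vskip5pt

The proof of Theorem A is modelled on the theory of semistable vector bundles. Its two main steps, \ref{quot} and \ref{limit}, are analogues of the conditions of $\Theta$-reductivity and S-completeness of \cite{AHH}, and the second uses elementary modifications as in \cite{Lan}. Theorem B is an analogue in characteristic $p$ of ``weakly admissible implies admissible''. As in the proofs of that statement by Berger and Kisin \cite{Ber,Kis}, and of its function field version by Hartl \cite{Har}, the main tool is a slope filtration theorem, here Kedlaya's \cite{Ked}. The final gluing step follows \cite[\S1.3]{Kis}.

\section{Semisimple Langlands parameters for $GL_n(F)$}

The notation is that of the introduction. Local class field theory is normalized so that $\pi$ corresponds to a geometric Frobenius. We write $\unr(t)$ for the unramified character with value $t$ at $\pi$, and $\omega$ for the mod $p$ cyclotomic character.

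\subsection{Langlands parameters with coefficients}

\begin{Pt}\label{rings}
Let $\Gamma\simeq\bbZ_p$ be the Galois group, and $k'$ the residue field, of the cyclotomic $\bbZ_p$-extension of $F$. For a $W$-algebra $R$ in which $p$ is nilpotent, let
$$\bfA_R=R_1((T)),\qquad R_1:=W(k')\otimes_{\bbZ_p}R,$$
be the coefficient ring of \cite{EG}, with its commuting $R$-linear actions of $\varphi$ and $\Gamma$. The ring $R_1$ is a product of copies of $R$, which $\varphi$ permutes cyclically. If $pR=0$, then $\varphi(T)=T^p$ and $\gamma(T)\in T\cdot k'[[T]]^\times$ for $\gamma\in\Gamma$.

A \emph{parameter} over $R$ is an object of some $\cX_n(R)$: a projective $\bfA_R$-module $D$ of rank $n$ with commuting semilinear actions of $\varphi$ and $\Gamma$, such that $\varphi^*D\simeq D$ and $\Gamma$ acts continuously. A \emph{subparameter} is a $\Gamma$-stable submodule $E$ with $\varphi^*E=E$ such that $D/E$ is projective of constant rank.

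We use two kinds of topological coefficient rings.
\begin{itemize}
\item A \emph{special ring} is a noetherian $W$-algebra $B$, complete for an ideal $I\ni p$, such that $B/I$ is of finite type over $k$. A homomorphism $B\to B'$ of special rings is \emph{adic} if $IB'$ is an ideal of definition.
\item A \emph{valued field} is an algebraically closed field $\kappa$ over $W$, complete for a non-trivial non-archimedean absolute value with $|W|\leq1$ and $|p|<1$. Its valuation ring $\cO_\kappa$ has the $\varpi$-adic topology, where $0<|\varpi|<1$. If $p=0$ in $\kappa$, we write $\cO_\kappa^\delta$ for the same ring with the discrete topology.
\end{itemize}
A parameter over $B$ or $\cO_\kappa$ is a compatible system of parameters over the $B/I^m$ or the $\cO_\kappa/\varpi^m$. We view it as a finite projective module over the corresponding inverse limit $\bfA_B$ or $\bfA_{\cO_\kappa}$. The ring $\bfA_B$ is noetherian and $I$-adically complete. When we speak of a parameter over a field, the field is given the discrete topology.
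\end{Pt}

\begin{Pt}\label{facts}
We need the following results of Emerton and Gee \cite{EG}.
\begin{itemize}
\item[(a)] (\S3.2, \S5.5.) $\cX_n$ is a limit preserving noetherian formal algebraic stack, its diagonal is affine and of finite presentation, and $\cX_{n,\red}$ is of finite type over $k$.
\item[(b)] (\S5.1, \S5.2.) Let $D,D'$ be parameters over a $W/p^a$-algebra $R$ of finite type. There is a complex $C$ of finite projective $R$-modules in degrees $0,1,2$, the Herr complex, such that
$$H^0(C\otimes_RR')=\Hom(D_{R'},D'_{R'}),\qquad H^1(C\otimes_RR')=\Ext^1(D_{R'},D'_{R'})$$
for every $R$-algebra $R'$. At $k$-points it computes Galois cohomology. (In \cite{EG} the rings are of finite type over $\bbZ/p^a$; the general case follows since the stacks preserve limits.)
\item[(c)] (\S7.2.) $\cX_1=[\Spf\Lambda/\widehat{\bbG}_m]$, where $\Lambda=W[[o_F^\times]]\langle t^{\pm1}\rangle$ parametrizes the characters of $F^\times$ and $t$ is the value at $\pi$.
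\item[(d)] (\S3.6.) Over an artinian local $W$-algebra with residue field $k$, parameters are the same as continuous representations of $G_F$.
\end{itemize}

By (a) we may fix a smooth surjection $\Spf A\to\cX_n$ with $A$ special. Let $I_A$ be the largest ideal of definition of $A$, so that $\Spec A/I_A$ is the preimage of $\cX_{n,\red}$. Every parameter of rank $n$ over $\cO_\kappa$, $\cO_\kappa^\delta$ or an algebraically closed field lifts to this chart, because these rings are strictly henselian.

By (b) and passage to the limit, for two parameters $D,D'$ over a special ring $B$ there is a finite $B$-module $Q$ with
\begin{equation}\label{Q}
\Hom(D_R,D'_R)=\Hom_B(Q,R)
\end{equation}
for every continuous homomorphism from $B$ to one of the above coefficient rings $R$. In particular, there is a universal morphism $D\to D'$ over the $I$-adic completion of $\Sym_BQ$.

By (c), a parameter of rank one over a field $K\supset k$ has the form $\chi\cdot\unr(t)$, where $t\in K^\times$ and $\chi:F^\times\to k^\times$ is trivial on $\pi$. Here $\unr(t)$ is induced from the $\varphi$-module of rank one over $\bbF_{p^f}\otimes K$ on which $\varphi^f=t$. For any parameter $D$ over $K$, we define $t(D)\in K^\times$ by $\det D\simeq\chi\cdot\unr(t(D))$.
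\end{Pt}

\begin{Lem}\label{constant}
Let $B$ be a special ring and $J\subset\bfA_B$ an ideal such that $\varphi(J)\bfA_B=J$. Then $J=\fc\bfA_B$ for an ideal $\fc\subset B$.
\end{Lem}

\begin{proof}
We show that $J$ is generated by the coefficients of its elements. This suffices, since a $\varphi$-stable ideal of $B_1$ comes from $B$. Ideals of $\bfA_B$ are $I$-adically closed, so we may assume that $B$ is discrete, say with $p^aB=0$.

Fix $j\geq0$ and let $\tau:\bfA_B\to\bfA_B[\epsilon]/(\epsilon^{j+1})$ be the continuous $B_1$-algebra homomorphism with $\tau(T)=T+\epsilon$. Its components are the Hasse derivatives $\partial^{[0]},\dots,\partial^{[j]}$. As $\varphi$ comes from a lift of Frobenius on a $p$-torsion free ring, we can write $\varphi^m(T)=\sum_{i\leq m}p^ix_i^{p^{m-i}}$, and only the terms with $i<a$ survive in $\bfA_B$. Now $\tau(x)\equiv x\bmod\epsilon$ for every $x$, so $\tau(x^{p^l})=x^{p^l}$ as soon as $l$ is large in terms of $a$ and $j$. Hence, for large $m$, the map $\tau$ fixes $\varphi^m(T)$, and therefore all of $\varphi^m(\bfA_B)$. Since $\varphi^m(J)$ generates $J$, it follows that $J$ is stable under $\partial^{[j]}$.

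The ideal $J^+=J\cap B_1[[T]]$ is $T$-adically closed. So for $g\in J^+$ we have
$$g(0)=\sum_{j\geq0}(-T)^j\partial^{[j]}g\in J^+.$$
Applying this to $(g-g(0))/T$, and so on, we find that all coefficients of $g$ lie in $J$.
\end{proof}

\begin{Pt}\label{smith}
Let $u:D\to D'$ be a morphism of parameters over a special ring $B$. By \ref{constant}, the ideal of $j\times j$ minors of $u$ is $\fc_j\bfA_B$ for an ideal $\fc_j\subset B$. A morphism over $\cO_\kappa$ is pulled back from a special ring, by (\ref{Q}). So its ideals of minors are generated by finitely generated ideals of $\cO_\kappa$, which are principal.

Now let $R$ be $B$ or $\cO_\kappa$, and suppose that $\fc_j$ is generated by a non-zero-divisor $c_j$ for $j\leq r$, and is zero for $j>r$. This is automatic for $R=\cO_\kappa$. Zariski locally on $\Spec\bfA_R$, some entry of the matrix of $u$ generates $(c_1)$. Using it as a pivot and proceeding by induction, we find local bases in which
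$$u=\diag(e_1,\dots,e_r,0,\dots,0),\qquad e_j=c_j/c_{j-1},\qquad e_j\mid e_{j+1},$$
where $c_0=1$. The elements $e_j$ and $e_{j+1}/e_j$ lie in $R$, as one sees by taking constant coefficients.

In particular, the kernel of $u$ and the saturation $\{v\in D' : e_rv\in\im u\}$ of its image are direct summands. Their formation commutes with pull-back by $\varphi$ and $\Gamma$, since these fix the $e_j$. So they are subparameters.
\end{Pt}

\subsection{Subparameters in families}

We show that the subparameters of a given family form a bounded family. The issue is that their determinants could a priori move arbitrarily far in the formal directions of $\Spf\Lambda$. The next lemma rules this out. Its proof is a limit argument with lattices of bounded height, of the kind used in \cite{Liu}.

\begin{Lem}\label{algebraize}
Let $D$ be a parameter over the discrete ring $V=k[[z]]$, and let $\widehat D$ be its $z$-adic completion. Then every subparameter $\widehat L\subset\widehat D$ is the completion of a subparameter of $D$.
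\end{Lem}

\begin{proof}
View $D$ as an \'etale $\varphi$-module over the principal ideal domain $V((T))$, and let $\fM$ be the $V[[T]]$-span of a basis. For a lattice $\fN$, write $\varphi^*\fN$ for the lattice spanned by $\varphi(\fN)$. Choose $h\geq0$ with $T^h\fM\subset\varphi^*\fM\subset T^{-h}\fM$. Put
$$\fN_m:=(\fM/z^m)\cap(\widehat L/z^m)\subset D/z^m.$$
This is a $k[[T]]$-lattice in $\widehat L/z^m$. Since $\varphi$ is flat on $k[[T]]$, we have $T^h\fN_m\subset\varphi^*\fN_m\subset T^{-h}\fN_m$.

For $m'\geq m$, let $\fN\subset\fN_m$ be the image of $\fN_{m'}$. It is a lattice with $T^h\fN\subset\varphi^*\fN$. Let $c$ be the least integer with $T^c\fN_m\subset\fN$. Then $pc$ is the least integer with $T^{pc}\varphi^*\fN_m\subset\varphi^*\fN$. But
$$T^{c+2h}\varphi^*\fN_m\subset T^{c+h}\fN_m\subset T^h\fN\subset\varphi^*\fN,$$
so $pc\leq c+2h$ and $c\leq 2h$. Therefore the system $(\fN_m)$ is Mittag-Leffler, and the image of $\varprojlim\fN_m=\fM\cap\widehat L$ in $\fN_1$ contains $T^{2h}\fN_1$.

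Put $L:=D\cap\widehat L$. This is a saturated $\bfA_V$-submodule of $D$, stable under $\varphi$ and $\Gamma$. We have just seen that $L/z\to\widehat L/z$ is onto, so $L$ has completion $\widehat L$. Finally, $\varphi^*L\subset L$ are saturated submodules of $D$ of the same rank over $V((T))$, so they are equal.
\end{proof}

\begin{Prop}\label{quot}
Let $D$ be a parameter over a special ring $B$. There are finitely many \emph{adic} homomorphisms $B\to B_\beta$ and subparameters $E_\beta\subset D_{B_\beta}$ with the following property. Let $R$ be a field or a ring $\cO_\kappa$, and let $B\to R$ be continuous. Then every subparameter of $D_R$ is the pull-back of some $E_\beta$ along a continuous $B$-homomorphism $B_\beta\to R$.
\end{Prop}

\begin{proof}
Fix the rank $m\geq1$ of the subparameters. Let $L$ be the universal parameter of rank one over $\Lambda$. Let $Q$ be the $B\widehat\otimes_W\Lambda$-module (\ref{Q}) for the pair $(L,\wedge^mD)$, with finitely many generators $q_\beta$. Let $B'_\beta$ be the completion of $\Sym Q/(q_\beta-1)$. It carries a morphism $s:L\to\wedge^mD$. By \ref{constant}, the coordinates of $s$ generate an ideal $\fc\bfA_{B'_\beta}$. Modulo $\fc$ the morphism $s$ vanishes, hence so does the linear form on $Q$ which defines it. As $q_\beta\mapsto1$, we get $\fc=(1)$. Thus $s(L)$ is a section of $\bbP(\wedge^mD)$, invariant under $\varphi$ and $\Gamma$.

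By \ref{constant} again, the locus where this section lies in the Grassmannian is cut out by an ideal of $B'_\beta$. Let $B_\beta$ be the quotient and $E_\beta\subset D_{B_\beta}$ the resulting subparameter. If $E\subset D_R$ has rank $m$, then $\det E$ is a pull-back of $L$. The inclusion $\det E\subset\wedge^mD_R$ gives a linear form $Q\to R$ which is non-zero modulo the maximal ideal. After scaling, it sends some $q_\beta$ to $1$. So $E$ is a pull-back of $E_\beta$.

It remains to see that $B\to B_\beta$ is adic, i.e. that for $a\in1+\pi o_F$ the topologically nilpotent element $g=[a]-1\in\Lambda$ is nilpotent in $S=B_\beta/IB_\beta$. Suppose not, and let $\fp\subset S$ be maximal among the primes not containing $g$. Then $(S/\fp)[1/g]$ is a field, so $S/\fp$ has dimension one. It is a complete local domain with residue field $k$, and its normalization is $V=k[[z]]$. The composite $B/I\to V$ gives a parameter $\wedge^mD_V$ over the discrete ring $V$, whose completion contains the pull-back $\widehat L$ of $L$. By \ref{algebraize}, $\widehat L$ comes from a morphism $\Spec V\to\cX_1$. As $V$ is reduced, this morphism factors through $\cX_{1,\red}$, on which $g=0$. This contradicts $g\notin\fp$.
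\end{proof}

\noindent Parameters over a field form an abelian category in which all objects have finite length. For such a parameter $D$ we put
$$S(D):=\{t(E) : E\subset D\text{ a subparameter}\}.$$
This set is finite, by the Jordan-H\"older theorem.

\begin{Cor}\label{fields}
Let $k\subset K\subset K'$ be algebraically closed fields and let $D$ be a parameter over $K$.
\begin{itemize}
\item[(i)] The pairs $({\rm rank}\,E,\,t(E))$ which occur for the subparameters $E$ are the same for $D$ and for $D_{K'}$. In particular $S(D_{K'})=S(D)$, and $D_{K'}$ is simple if $D$ is.
\item[(ii)] If $D$ is simple, then $D\simeq\rho\otimes\unr(t)$ with $\rho$ an irreducible representation over $k$ and $t\in K^\times$.
\end{itemize}
\end{Cor}

\begin{proof}
(i) Apply \ref{quot} to the discrete ring $A/I_A$ and base change to $K$. This gives $K$-schemes of finite type parametrizing the subparameters of $D$ and of $D_{K'}$. The regular function $t(E_\beta)$ takes finitely many values on their $K$-points, hence the same values on their $K'$-points.

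(ii) Up to unramified twist, there are finitely many irreducible $\rho$ of dimension at most $n$. For each one, the condition $\Hom(\rho\otimes\unr(t),D)\neq0$ is closed in $\Spec(A/I_A)\times\bbG_m$, by (\ref{Q}). The images of these closed subsets contain all $k$-points of $\Spec A/I_A$, hence all points by Chevalley's theorem. Now $\rho\otimes\unr(t)$ is simple by (i).
\end{proof}

\subsection{The space of semisimple Langlands parameters}

\begin{Pt}\label{isog}
For a valued field $\kappa$, let $\cC_\kappa$ be the category of parameters over $\cO_\kappa$, with morphisms $\Hom(D,D')\otimes_{\cO_\kappa}\kappa$. Objects which are isomorphic in $\cC_\kappa$ are called \emph{isogenous}. By \ref{smith}, $\cC_\kappa$ is abelian, its subobjects are represented by subparameters, and extension of $\kappa$ is exact. The rank is additive, so all objects have finite length. Two objects are \emph{S-equivalent} if they have the same Jordan-H\"older factors, counted with multiplicity.
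\end{Pt}

\begin{Pt}\label{berk}
For a special ring $B$, let $\cM(B)$ be the space of multiplicative seminorms $x$ on $B$ such that $|b|_x\leq1$ for all $b$ and
$$r(x):=\max_{b\in I}|b|_x<1,$$
with the topology of pointwise convergence. The function $r$ is continuous and the sets $\{r\leq c\}$, $c<1$, are compact. Hence $\cM(B)$ is locally compact and Hausdorff, it is compact if $B$ is discrete, and \emph{adic homomorphisms induce proper maps}. Every point is represented by a continuous homomorphism $B\to\cO_\kappa$, and two representatives become equal in a common extension. On $\cM(A)$ we define $r$ using $I_A$.
\end{Pt}

\begin{Def}
For $x,y\in\cM(A)$, write $x\sim y$ if $x$ and $y$ have representatives in one valued field for which the two parameters are S-equivalent. The \emph{space of semisimple Langlands parameters} is the topological quotient
$$X_n:=\cM(A)/\sim.$$
The \emph{space of semisimple mod $p$ Langlands parameters} is the image $\oX_n\subset X_n$ of $\cM(A/I_A)$.
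\end{Def}

\noindent The relation $\sim$ is transitive because two extensions of a valued field embed in a third one.

\begin{Th}\label{main}
\begin{itemize}
\item[(i)] $X_n$ is locally compact and Hausdorff, and $\cM(A)\to X_n$ is proper. The subspace $\oX_n$ is compact. The classes of the objects which remain simple over all extensions form an open subset of $X_n$.
\item[(ii)] Every parameter of rank $n$ over a special ring $B$ induces a continuous map $\cM(B)\to X_n$. In particular, $X_n$ does not depend on the chart.
\item[(iii)] Every continuous map from $\cM(A)$ to a Hausdorff space which is constant on isogeny classes factors through $X_n$.
\item[(iv)] Let $K$ be $k$ or a finite extension of $W[1/p]$, embedded in a valued field $\kappa$. Two continuous representations of $G_F$ over $K$ are S-equivalent in $\cC_\kappa$ if and only if their semisimplifications are isomorphic. In particular, the points of $\oX_n$ defined over $k$ are the isomorphism classes of semisimple representations $G_F\to GL_n(k)$.
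\end{itemize}
\end{Th}

\begin{Pt}\label{flow}
The group $\mathbb{R}_{>0}$ acts on $\cM(A)$ by $x\mapsto x^s$, and the action respects $\sim$. As $s\to\infty$, the point $x^s$ converges to the trivial absolute value on the residue field of the centre of $x$. So the semisimplified reduction of a $p$-adic representation is a limit in $X_n$: it is the limit of the representation as $|p|$ tends to $0$.
\end{Pt}

\noindent We turn to the proof of \ref{main}. The main point is that a limit of isogenous pairs is an S-equivalent pair.

\begin{Prop}\label{limit}
Let $D,D'$ be parameters of rank $n$ over a special ring $B$. Let $Z\subset\Sigma\subset\cM(B)$ be the sets of points having a representative at which $D$ and $D'$ are isogenous, respectively S-equivalent. Then the closure of $Z$ is contained in $\Sigma$.
\end{Prop}

\begin{proof}
Let $C$ be the completion of $\Sym_BQ$, let $u:D_C\to D'_C$ be the universal morphism, and let $\fc_1,\dots,\fc_n\subset C$ be as in \ref{smith}. Cover the blow-up of $\Spec C$ along $\fc_1\cdots\fc_n$ by finitely many affine opens on which each $\fc_j$ is generated by a non-zero-divisor. Let $C_\alpha$ be the $I$-adic completions of their rings; the generators remain non-zero-divisors there. An isogeny over $\cO_\kappa$ gives a homomorphism $C\to\cO_\kappa$ under which all the $\fc_j$ become invertible, so it factors through some $C_\alpha$. Therefore $Z$ lies in the union of the images of the $\cM(C_\alpha)$. This union is closed by \ref{berk}. We show that it lies in $\Sigma$.

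Over $C_\alpha$, there are local bases $(v_i)$ of $D$ and $(v'_i)$ of $D'$ with $u(v_i)=e_iv'_i$, and $b_j:=e_{j+1}/e_j$ lies in $C_\alpha$. For $0\leq j\leq n-1$ put
$$N_j:=\{v\in D : u(v)\in e_{j+1}D'\}.$$
This module has the local basis consisting of the $(e_{j+1}/e_i)v_i$ for $i\leq j$ and the $v_i$ for $i>j$. The map $v\mapsto(v,u(v)/e_{j+1})$ makes it a direct summand of $D\oplus D'$, whose formation commutes with $\varphi$ and $\Gamma$. So $N_j$ is a parameter over $C_\alpha$. We have $N_0=D$, and $u/e_n$ is an isomorphism $N_{n-1}\simeq D'$.

For $1\leq j\leq n-1$, let $\iota:N_j\to N_{j-1}$ be the inclusion and $\mu:N_{j-1}\to N_j$ the multiplication by $b_j$. In the local bases,
$$\iota=\diag(\underbrace{b_j,\dots,b_j}_{j},1,\dots,1),\qquad\mu=\diag(\underbrace{1,\dots,1}_{j},b_j,\dots,b_j).$$
Now specialize along a continuous homomorphism $C_\alpha\to\cO_\kappa$. If $b_j$ does not map to $0$, then $\iota$ becomes an isogeny. If $b_j$ maps to $0$, then we get exact sequences
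$$0\to\im\iota\to N_{j-1}\to\im\mu\to0,\qquad0\to\im\mu\to N_j\to\im\iota\to0.$$
In both cases $N_{j-1}$ and $N_j$ become S-equivalent. Hence so do $D$ and $D'$.
\end{proof}

\begin{Cor}\label{closed}
In the situation of \ref{limit}, the set $\Sigma$ is closed.
\end{Cor}

\begin{proof}
Applying \ref{quot} repeatedly, we find finitely many adic $B\to B_\beta$, each with filtrations of $D_{B_\beta}$ and $D'_{B_\beta}$ by subparameters, from which every pair of such filtrations over a ring $\cO_\kappa$ is pulled back. Let $Z_\beta\subset\cM(B_\beta)$ be the set where $\gr D$ and $\gr D'$ are isogenous. Taking Jordan-H\"older filtrations, we see that $\Sigma$ is covered by the images of the $Z_\beta$. By \ref{limit}, the closure $\overline{Z}_\beta$ maps into $\Sigma$. So $\Sigma$ is the union of the images of the $\overline Z_\beta$, and these are closed by \ref{berk}.
\end{proof}

\begin{Pt}
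Call a parameter over $\cO_\kappa$ \emph{algebraic} if $p=0$ in $\kappa$ and it is the completion of a parameter over $\cO_\kappa^\delta$. Since $\cO_\kappa$ is reduced, this holds if and only if all its reductions modulo $\varpi^m$ lie in $\cX_{n,\red}$, i.e. if and only if $r(x)=0$ for any lift $x$ to the chart.
\end{Pt}

\begin{Lem}\label{serre}
Algebraic parameters are stable under subparameters, quotients, extensions and isogenies. In particular, if $x\sim y$ and $r(x)=0$, then $r(y)=0$.
\end{Lem}

\begin{proof}
For subparameters and quotients, apply \ref{quot} to $B=A/I_A$: the rings $B_\beta$ are then discrete.

Let $D$ be an extension of two algebraic parameters, with Herr complex $C$ over $\cO_\kappa$. A perfect complex over $\cO_\kappa$ is a direct sum of shifts of complexes $\cO_\kappa$ and $\cO_\kappa\stackrel{c}{\to}\cO_\kappa$, so $\varprojlim H^1(C/\varpi^m)=H^1(C)$. Hence there is an algebraic extension which is isomorphic to $D$ modulo every $\varpi^m$, and $D$ is algebraic.

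Finally, let $D$ be the completion of a parameter $D^\delta$ over $\cO_\kappa^\delta$, and let $D'$ be a parameter with $cD\subset D'\subset D$, $c\neq0$. By \ref{smith}, $D/D'$ is a finitely presented module of projective dimension at most one over $\bfA_{\cO_\kappa^\delta}$. So the kernel of $D^\delta\to D/D'$ is finite projective. It is \'etale because $\varphi$ is flat, and $\Gamma$ acts continuously on it because it lies between $cD^\delta$ and $D^\delta$. Its completion is $D'$.
\end{proof}

\begin{Pt}
\emph{Proof of Theorem \ref{main}.} (i) The graph of $\sim$ is the image of the set $\Sigma\subset\cM(A\widehat\otimes_WA)$ under the proper map to $\cM(A)\times\cM(A)$. It is therefore closed, by \ref{closed}.

We claim that the saturation of a compact set is compact. As the graph is closed, it suffices to bound $r$ away from $1$ on the saturation. Suppose that $x_i\sim y_i$ with $r(x_i)\leq c<1$ and $r(y_i)\to1$. Define $s_i\to\infty$ by $r(y_i^{s_i})=1/2$. Then $r(x_i^{s_i})\to0$, so the pairs $(x_i^{s_i},y_i^{s_i})$ have a cluster point $(x,y)$ with $r(x)=0$ and $r(y)=1/2$. We have $x\sim y$ because the graph is closed, and this contradicts \ref{serre}. The claim follows.

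The quotient of a locally compact Hausdorff space by an equivalence relation under which compact sets have compact saturation is locally compact and Hausdorff, and the quotient map is proper \cite[I, \S10.4]{Bou}. The subspace $\oX_n$ is compact because $\cM(A/I_A)$ is. The locus of non-simple objects is closed by \ref{quot} and \ref{berk}.

\vskip3pt
(ii) We have $\Spf B\times_{\cX_n}\Spf A=\Spf B'$ with $B\to B'$ adic. The map $\cM(B')\to\cM(B)$ is proper and surjective, hence a quotient map, and $\cM(B')\to\cM(A)\to X_n$ is continuous.

\vskip3pt
(iii) It suffices to show that an extension $0\to E\to D\to E'\to0$ over $\cO_\kappa$ has the same image as $E\oplus E'$. Push the extension out along multiplication by a variable $z$ on $E$. By smoothness, the resulting family lifts to a continuous homomorphism $A\to\cO_\kappa[[z]]$. Evaluation at $z=a$, $|a|<1$, gives points $x_a\in\cM(A)$ with $x_a\to x_0$ as $a\to0$. The parameter at $x_a$ is isogenous to $D$ for $a\neq0$, and the parameter at $x_0$ is $E\oplus E'$.

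\vskip3pt
(iv) After a finite extension of $K$, all Jordan-H\"older factors are absolutely irreducible. Such a factor stays simple in $\cC_\kappa$. Indeed, apply \ref{quot} to $B=k$, respectively $B=\cO_K$. A proper non-zero subparameter over $\cO_\kappa$ would give one over $k$, respectively over the integers of a finite extension of $K$, by the Nullstellensatz for $B_\beta$, respectively for the affinoid algebra $B_\beta[1/p]$. This is excluded by \ref{facts}(d). Non-isomorphic factors stay non-isomorphic, by (\ref{Q}). \qed
\end{Pt}

\subsection{Semistable reduction of mod $p$ Langlands parameters}

\begin{Def}
Let $\kappa$ be a valued field of characteristic $p$. A parameter $D$ over the field $\kappa$ is \emph{semistable} if $|t(D)|=1$ and $|t(E)|\leq1$ for all subparameters $E\subset D$. A non-zero semistable $D$ is \emph{stable} if the inequality is strict for $E\neq0,D$. A direct sum of stable parameters is \emph{polystable}.
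\end{Def}

\begin{Th}\label{reduction}
A parameter over $\kappa$ extends to $\cO_\kappa^\delta$ if and only if it is semistable.
\end{Th}

\begin{Cor}\label{points}
Passage to the generic fibre is an equivalence from the full subcategory of algebraic objects of $\cC_\kappa$ to the category of semistable parameters over $\kappa$. Simple objects correspond to stable parameters. Hence the points of $\oX_n$ are the polystable parameters of rank $n$ over valued fields of characteristic $p$, up to extension of the field.
\end{Cor}

\begin{proof}
The functor is fully faithful by (\ref{Q}) and essentially surjective by \ref{reduction}. A subparameter $E$ of a semistable parameter is semistable if and only if $|t(E)|=1$. Together with \ref{serre}, this gives the remaining assertions.
\end{proof}

\noindent The proof of \ref{reduction} takes up the rest of this subsection and the next one. We begin with a form of Dwork's trick.

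\begin{Lem}\label{dwork}
Let $K\supset k$ be a field with a non-archimedean absolute value. Let $P,P'$ and $Y=\sum Y_iT^i$ be matrices over $\bfA_K$ such that $Y=P\varphi(Y)P'$, where $P$ and $P'$ have poles of order at most $h$.
\begin{itemize}
\item[(i)] If all coefficients of $P$ and $P'$ have norm at most $1$, then $\sup_i|Y_i|=\max_{i\leq2h}|Y_i|$.
\item[(ii)] If $P$ and $P'$ converge on some punctured disc around $T=0$, then so does $Y$.
\end{itemize}
\end{Lem}

\begin{proof}
We have $Y_i=\sum_{a+pj+b=i}P_a\varphi(Y_j)P'_b$, and for $i>2h$ only indices $j<i$ occur. This gives (i). For (ii), choose $0<\epsilon<1$ and $C$ with $|P_a|\epsilon^a\leq C$ and $|P'_b|\epsilon^b\leq C$, and put $y_i=|Y_i|\epsilon^i$. Then $y_i\leq\max_{j<i}C^2\epsilon^{(p-1)j}y_j$ for $i>2h$. As $C^2\epsilon^{(p-1)j}\leq1$ for large $j$, the $y_i$ are bounded.
\end{proof}

\begin{Pt}
\emph{The condition is necessary.} Suppose that $D$ extends to $\cO_\kappa^\delta$. Then $t(D)$ is a unit, by \ref{facts}(c). Let $E\subset D$ have rank $m$. The line $\det E\subset\wedge^mD$ has a basis $s$ with $\varphi(s)=cus$, where $u\in\bfA_k^\times$ and $c\in\kappa$ satisfies $c^f=t(E)$. Write the $m$-th exterior power of the extension as a direct summand of a free module, and extend $\varphi$ by zero on the complement. In coordinates we get $s=c^{-1}P\varphi(s)$, where $P$ has coefficients in $\cO_\kappa$. If $|c|>1$, then $\|s\|:=\sup|s_i|$ is finite by \ref{dwork}(i), and $\|s\|\leq|c|^{-1}\|s\|$. This is impossible, so $|t(E)|\leq1$.
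\end{Pt}

\begin{Pt}\label{todiscrete}
\emph{Reduction of the converse to discrete valuations.} Let $D$ be semistable. Choose a finitely generated extension $K_0\subset\kappa$ of $k$ over which $D$ is defined and which contains $S(D)$. Call a valuation $v$ of $K_0/k$ \emph{good} if $D$ extends to the valuation ring of an algebraically closed, non-trivially valued extension $L$ of $(K_0,v)$. This means that the affine $K_0$-scheme of finite type $\Spec K_0\times_{\cX_n}\Spec A/I_A$ has an $L$-point at which a fixed finite set of generators of $A/I_A$ is integral. By quantifier elimination for algebraically closed valued fields \cite{Rob}, this condition does not depend on $L$, and it is a Boolean combination of finitely many conditions $v(g_i)\geq0$ with $g_i\in K_0^\times$.

Choose a projective model $Z$ of $K_0$ on which the $g_i$ and the elements of $S(D)$ define morphisms to $\bbP^1$. The sign of a valuation on each of these functions depends only on its centre on $Z$. By \ref{fields}(i), both goodness and the semistability of $D$ therefore depend only on the centre. Every point of $Z$ is the centre of a valuation which is trivial or discrete, and the trivial valuation is good. After completing $K_0$, we are reduced to Proposition \ref{discrete} below.
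\end{Pt}

\subsection{Semistable reduction in the discretely valued case}

Let $K\supset k$ be a complete discretely valued field, with valuation ring $\cO$ and uniformizer $\varpi$. In this subsection $S:=\cO_1((T))\subset\bfA_K$ is the coefficient ring attached to the discrete ring $\cO$. It is a product of principal ideal domains.

\begin{Prop}\label{discrete}
Let $D$ be a parameter over $K$ with $|t(D)|=1$ and $|t(E)|\leq1$ for all subparameters $E$. Then $D$ extends to the discrete ring $\cO$.
\end{Prop}

\begin{Pt}\label{robba}
Let $\Delta$ be the rigid open unit disc with coordinate $T$ over $K_1$. It is a disjoint union of discs over $K$. Let $\Delta^*$ be the locus $T\neq0$. The group $\Gamma$ acts on $\Delta$ preserving $|T|$, and $\varphi$ acts by $T\mapsto T^p$ together with a cyclic permutation of the components. Let $\cR$ be the Robba ring, of germs of functions on the annuli $r<|T|<1$. Let $\cR^{\rm int}\subset\cR^{\rm bd}=\cR^{\rm int}[1/\varpi]$ be the subrings of series with integral, respectively bounded, coefficients. The map $S\to\cR^{\rm int}$ is an isomorphism modulo every power of $\varpi$.

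The degree of a $\varphi$-module over $\cR$ is the Gauss valuation of the determinant of $\varphi$, summed over the components, and its slope is the degree divided by the rank. Kedlaya's theorem \cite[Thm. 1.7.1]{Ked}, which allows $K$ to have characteristic $p$, states that a $\varphi$-module over $\cR$ has a unique filtration by saturated $\varphi$-submodules whose graded pieces are pure of increasing slopes. To be pure of slope $0$ means to have a basis in which the matrix of $\varphi$ lies in $GL_n(\cR^{\rm int})$. (One applies the theorem on one component, to the power of $\varphi$ which preserves it, and transports the result to the others by $\varphi^*$.)
\end{Pt}

\begin{Pt}\label{bundle}
\emph{The vector bundle attached to $D$.} Let $P$ be the matrix of $\varphi$ in a basis of $D$. If $P'$ is $T$-adically close to $P$, then $g\mapsto P\varphi(g)P'^{-1}$ is a contraction near the identity matrix, and its fixed point changes $P$ into $P'$. So we may assume that $P$ is analytic and invertible on a punctured disc $0<|T|<\epsilon$.

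Let $\cE_0$ be the trivial bundle on this punctured disc, and let $\cE_m=\varphi^{m*}\cE_0$, a bundle on $0<|T|<\epsilon^{1/p^m}$. The matrix $P$ identifies $\cE_{m+1}$ with $\cE_m$ where the latter is defined. By gluing we obtain a vector bundle $\cE=\cE(D)$ on $\Delta^*$ with $\varphi^*\cE\simeq\cE$. We extend it to $\Delta$ by means of the basis.

By \ref{dwork}(ii), the matrices of morphisms of parameters, and of the elements of $\Gamma$, converge near $T=0$. They extend to $\Delta^*$ by pull-back under $\varphi$. So $D\mapsto\cE(D)|_{\Delta^*}$ is an exact tensor functor, and $\Gamma$ acts on $\cE|_{\Delta^*}$. The description of the parameters of rank one in \ref{facts} shows that the degree of $\cE(D)\otimes\cR$ is a fixed positive multiple of $-\log|t(D)|$.
\end{Pt}

\begin{Lem}\label{descend}
Every saturated $\Gamma$-stable $\varphi$-submodule $\cF\subset\cE\otimes\cR$ is equal to $\cE(E)\otimes\cR$ for a subparameter $E\subset D$.
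\end{Lem}

\begin{proof}
View $\cF$ as a subbundle of $\cE$ on an annulus $r<|T|<1$. There $\cE$ is the Frobenius pull-back of its restriction to $r^p<|T|<1$, so it has a canonical connection. Near the boundary $\cF=\varphi^*\cF$ is horizontal, so it is horizontal on the whole annulus by analytic continuation. By Cartier descent, $\cF$ is the pull-back of a subbundle on $r^p<|T|<1$. This subbundle agrees with $\cF$ near the boundary, hence extends it. Iterating, we extend $\cF$ to a subbundle on $\Delta^*$ which is $\Gamma$-stable and satisfies $\varphi^*\cF=\cF$.

We show that $\cF$ is meromorphic at $T=0$. Let $m$ be its rank. On a small punctured disc $0<|T|\leq\epsilon'$ the line bundle $\det\cF$ is trivial \cite{Laz}. A generator is a vector $s$ of Laurent series with $(\wedge^mP)\varphi(s)=\lambda s$ for a unit $\lambda$. On each component, a unit has the same dominant monomial at all radii, and $P^{-1}$ is meromorphic. So there is $b>0$ such that the supremum norms on circles satisfy
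$$|s|_{\rho^p}=|\varphi(s)|_\rho\leq\rho^{-b}|s|_\rho\qquad(0<\rho\leq\epsilon').$$
Thus $\rho^{b/(p-1)}|s|_\rho$ does not increase under $\rho\mapsto\rho^p$, and it stays bounded as $\rho\to0$. Therefore $s$ has at most a pole at $T=0$.

So $s$ is the Pl\"ucker vector of a submodule $E\subset D$ of rank $m$, stable under $\varphi$ and $\Gamma$. The subbundles $\cE(E)$ and $\cF$ agree near $T=0$, hence everywhere.
\end{proof}

\begin{Pt}
\emph{Proof of Proposition \ref{discrete}.} The $\varphi$-module $\cE\otimes\cR$ has degree $0$. Suppose that it is not pure. The first step of its slope filtration then has negative degree, and is $\Gamma$-stable by uniqueness. By \ref{descend} it gives $E\subset D$ with $|t(E)|>1$, which is excluded. So $\cE$ has a basis $e$ on an annulus $r<|T|<1$ in which the matrix of $\varphi$ lies in $GL_n(\cR^{\rm int})$.

We first construct a lattice for $\varphi$. Using $e$, glue $\cE$ to the trivial bundle on $r<|T|\leq\infty$. By GAGA, the resulting bundle on the projective line is algebraic, hence trivial on the affine line. So $\cE$ has a basis $e'=eG$ on $\Delta$, with $G$ analytic and invertible near the circle $|T|=1$. In particular $G\in GL_n(\cR^{\rm bd})$. The matrix of $\varphi$ in the basis $e'$ and its inverse are analytic on $\Delta^*$, meromorphic at $0$, and have entries in $\cR^{\rm bd}$. Hence they have entries in $S[1/\varpi]$. Viewing $e'$ as a basis of $D$, put
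$$M:=S[1/\varpi]e'\cap\cR^{\rm int}e\subset D.$$
By \ref{robba}, an $S$-lattice in $S[1/\varpi]e'$ is determined by its $\cR^{\rm int}$-span, and every $\cR^{\rm int}$-lattice occurs. So $M$ is free of rank $n$ over $S$, it spans $D$, and $\varphi^*M=M$.

It remains to deal with $\Gamma$. Let now $P$ and $G_\gamma$ be the matrices of $\varphi$ and $\gamma\in\Gamma$ in a basis of $M$, so that
$$G_\gamma=P\varphi(G_\gamma)\gamma(P)^{-1}.$$
The poles of $P$ and $\gamma(P)^{-1}$ are bounded by some $h$ independent of $\gamma$. By \ref{dwork}(i), $G_\gamma$ has entries in $S[1/\varpi]$, so $\gamma M$ is commensurable with $M$. By continuity, $G_\gamma\equiv1\bmod T^{2h+1}$ for $\gamma$ in an open subgroup, and for these $\gamma$ the same lemma shows that $G_\gamma$ has entries in $S$. So $M'=\sum_\gamma\gamma M$ is a finite sum. It is a $\Gamma$-stable lattice with $\varphi^*M'=M'$. The action of $\Gamma$ on $M'$ is continuous, because the topology of $S$ is induced from that of $\bfA_K$. This proves \ref{discrete}, and with it Theorem \ref{reduction}. \qed
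\end{Pt}

\subsection{Mod $p$ Satake parameters}

\begin{Pt}\label{components}
Let $\sigma$ be a Serre weight of $GL_n(\bbF_{p^f})$, with $p$-restricted highest weight $(\lambda_{\tau,i})$. It is called \emph{non-Steinberg} if there is no $i$ such that $\lambda_{\tau,i}-\lambda_{\tau,i+1}=p-1$ for all embeddings $\tau$.

By \cite[\S5.5, \S6.5]{EG}, the irreducible components $\cX^\sigma$ of $\cX_{n,\red}$ are indexed by the Serre weights and have the following property. There are characters $\chi_1,\dots,\chi_n:F^\times\to k^\times$, trivial on $\pi$ and determined by $\sigma$, a dense open $\cU\subset\cX^\sigma$ and an \emph{eigenvalue morphism} $(t_1,\dots,t_n):\cU\to\bbG_m^n$, such that every $k$-point of $\cU$ has a unique complete flag of subrepresentations, with $i$-th graded piece $\chi_i\cdot\unr(t_i)$. If $\sigma$ is non-Steinberg, the eigenvalue morphism is dominant.

Put $T_i:=t_1\cdots t_i$. At a $k$-point of $\cU$, the only subrepresentations are the members of the flag. By \ref{quot} and Chevalley's theorem, it follows that at every geometric point $D$ of $\cU$ there are subparameters of each rank $i$, and that they satisfy $t(E)=T_i$. So
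\begin{equation}\label{SD}
S(D)=\{1,T_1,\dots,T_n\}.
\end{equation}

On the automorphic side, let $\cH(\sigma)$ be the endomorphism algebra of the compact induction of $\sigma$ from $GL_n(o_F)$ to $GL_n(F)$. The mod $p$ Satake isomorphism \cite{Her} gives
$$\cH(\sigma)=k[T_1,\dots,T_{n-1},T_n^{\pm1}].$$
As in \cite{Lee}, we match the $i$-th standard generator with the function $T_i$ on $\cU$. A point of $\Spec\cH(\sigma)$ is \emph{supersingular} if $T_1=\dots=T_{n-1}=0$ there.

Let $\tX^\sigma$ be the normalization of $\cX^\sigma$, and let $\Spec\tA_\sigma$ be its pull-back to the chart. This is a normal $k$-scheme of finite type.
\end{Pt}

\begin{Th}\label{satake}
Let $\sigma$ be any Serre weight.
\begin{itemize}
\item[(i)] The functions $T_i$ extend to $\tX^\sigma$ and define an integral homomorphism $\cH(\sigma)\to\cO(\tX^\sigma)$.
\item[(ii)] If $\sigma$ is non-Steinberg, this homomorphism is an isomorphism, and $\cM(\tA_\sigma)\to\cM(\cH(\sigma))$ is surjective.
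\item[(iii)] Let $y$ be a geometric point of $\tX^\sigma$ with $T_i(y)\neq0$. Then $D_y$ has a subparameter $E$ of rank $i$ with $t(E)=T_i(y)$. In particular, irreducible representations have supersingular Satake parameters.
\end{itemize}
\end{Th}

\begin{proof}
(i) A prime of height one of $\tA_\sigma$ gives a discrete valuation ring over which $D$ is defined and whose generic point maps to $\cU$. By \ref{reduction} and (\ref{SD}), the $T_i$ are integral there and $T_n$ is a unit. By normality we get $\cH(\sigma)\to\cO(\tX^\sigma)$.

Let $K$ be the function field of an irreducible component of $\Spec\tA_\sigma$, so that $\cO(\tX^\sigma)\subset K$. Suppose that $g\in\cO(\tX^\sigma)$ is not integral over $\cH(\sigma)$. Then there is a discrete valuation of $K$ with $|\cH(\sigma)|\leq1$ and $|g|>1$. Embed $K$ isometrically in a valued field $\kappa$. By (\ref{SD}), $D_\kappa$ is semistable, so by \ref{reduction} it extends to $\Spec\cO_\kappa\to\cX_n$. This morphism factors through the closed substack $\cX^\sigma$. As $\tX^\sigma\to\cX^\sigma$ is finite, the given $\kappa$-point of $\tX^\sigma$ extends to an $\cO_\kappa$-point. Hence $|g|\leq1$, a contradiction.

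\vskip3pt
(ii) The homomorphism is injective because the eigenvalue morphism is dominant. Let $Y_1\subset\bbG_m^n$ be the affine open set on which no ratio of two of the characters $\chi_i\cdot\unr(t_i)$, with distinct indices, equals $1$ or $\omega$. Put $D_1=\chi_1\cdot\unr(t_1)$. Suppose that we have constructed an affine $Y_i\to Y_1$ and a successive extension $D_i$ of the first $i$ characters over $Y_i$. By local Tate duality, the Herr complex of the pair $(\chi_{i+1}\cdot\unr(t_{i+1}),D_i)$ has $H^0=H^2=0$ at all $k$-points. So it is a vector bundle placed in degree one. Let $Y_{i+1}$ be its total space and $D_{i+1}$ the universal extension.

The scheme $Y_n$ is integral, and the image of $Y_n\to\cX_{n,\red}$ contains all $k$-points of a dense open subset of $\cX^\sigma$. As $\cX^\sigma$ is an irreducible component, we obtain a dominant morphism $Y_n\to\cX^\sigma$, hence an inclusion $\cO(\tX^\sigma)\subset k(Y_n)$. But $k(Y_n)$ is purely transcendental over $k(t_1,\dots,t_n)$, which is the fraction field of the normal ring $\cH(\sigma)$. So $\cH(\sigma)$ is integrally closed in $k(Y_n)$, and the first assertion follows from (i).

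A point of $\cM(\cH(\sigma))$ which is a norm extends to $K$. As in (i), it then comes from an $\cO_\kappa$-point of $\tX^\sigma$. Norms are dense in $\cM(\cH(\sigma))$, since every point is the limit of the Gauss norms of small polydiscs around it. The image of the compact space $\cM(\tA_\sigma)$ is closed, so it is everything.

\vskip3pt
(iii) Choose $\tA_\sigma\to\cO_\kappa$ whose generic point maps to $\cU$ and whose closed point lies over $y$. Then $D_\kappa$ has a subparameter $E$ of rank $i$ with $t(E)=T_i$, and $|T_i|=1$. By \ref{points}, $E$ comes from a subparameter over $\cO_\kappa$. Reduce it modulo the maximal ideal and apply \ref{fields}(i).
\end{proof}

\begin{Cor}\label{corr}
Let $\mathbf{S}_n$ be the image of $\coprod_\sigma\cM(\tA_\sigma)$ in $\oX_n\times\coprod_\sigma\cM(\cH(\sigma))$. Then $\mathbf{S}_n$ is compact, and the first projection
$$L:\mathbf{S}_n\longrightarrow\oX_n$$
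is continuous and surjective, with finite fibres. The image of the second projection contains $\cM(\cH(\sigma))$ for every non-Steinberg $\sigma$.
\end{Cor}

\begin{proof}
The map $L$ is surjective because $\coprod\Spec\tA_\sigma\to\Spec A/I_A$ is finite and surjective. By \ref{satake}(iii), the value of $T_i$ at an $\cO_\kappa$-point of $\tX^\sigma$ is either $0$ or a product of the $t(E)$ over some of the Jordan-H\"older factors $E$ of $D_\kappa$. These factors depend only on the point of $\oX_n$, so the fibres of $L$ are finite. The rest follows from \ref{main} and \ref{satake}(ii).
\end{proof}

\subsection{The case $n=2$ and the chain of projective lines}

\begin{Pt}\label{ranktwo}
By \ref{points} and \ref{fields}(ii), the points of $\oX_2$ are of three types.
\begin{itemize}
\item[1.] The parameters $\rho\otimes\unr(t)$, with $\rho$ irreducible over $k$ and $|t|=1$.
\item[2.] The sums $\chi_1\unr(t_1)\oplus\chi_2\unr(t_2)$ with $|t_1|=|t_2|=1$.
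\item[3.] The non-split extensions with subobject $\chi_1\unr(t_1)$ and quotient $\chi_2\unr(t_2)$, where $|t_1|<1$ and $|t_1t_2|=1$.
\end{itemize}
In type 3, the ratio $t_1/t_2$ is transcendental over $k$. So the Herr complex has $H^0=H^2=0$, and $H^1$ has dimension $[F:\bbQ_p]$. For given characters, the extensions of type 3 therefore form a projective space of dimension $[F:\bbQ_p]-1$.
\end{Pt}

\begin{Pt}\label{lines}
Let now $F=\bbQ_p$, $\pi=p$ and $p\geq5$. Fix $\zeta:\bbQ_p^\times\to k^\times$ and let $\oX_{2,\zeta}\subset\oX_2$ be the locus where the determinant is $\omega\zeta$.

The space of Satake parameters with central character $\zeta$ of \cite{PS} has $p-1$ irreducible components, all of them affine lines. On each of them, for a suitable $0\leq r\leq p-2$ and a character $\eta$, the morphism $L_\zeta:\bbA^1\to X_\zeta$ is given by
$$t\longmapsto\big(\unr(t)\omega^{r+1}\oplus\unr(t^{-1})\big)\otimes\eta\quad(t\neq0),\qquad0\longmapsto\rho_0:=\ind(\omega_2^{r+1})\otimes\eta.$$
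For $r\neq p-2$ it is an open immersion into a component $\bbP^1$ of $X_\zeta$, and for $r=p-2$ it is the map $t\mapsto t+t^{-1}$. Each of the $p-1$ possible restrictions of $\omega^{r+1}\eta$ to inertia occurs once.

Let $\mathbb{D}$ be the disjoint union of the closed unit discs $\cM(k[t])$ in these $p-1$ lines. Define $\ell:\mathbb{D}\to\oX_{2,\zeta}$ as follows. It sends $t=0$ to $\rho_0$, and a point with $|t|=1$ to the direct sum above. It sends a point with $0<|t|<1$ to the unique non-split extension with subobject $\unr(t)\omega^{r+1}\eta$ and quotient $\unr(t^{-1})\eta$.
\end{Pt}

\begin{Th}\label{chain}
There is a unique homeomorphism $X_\zeta^{\rm an}\simeq\oX_{2,\zeta}$ under which $L_\zeta^{\rm an}|_{\mathbb{D}}$ corresponds to $\ell$. Here the analytification is taken over the trivially valued field $k$.
\end{Th}

\begin{proof}
Both $\ell$ and $L_\zeta^{\rm an}|_{\mathbb{D}}$ are surjective, by \ref{ranktwo} and \ref{lines}. They have the same fibres: both are injective on $0<|t|<1$, both identify two points with $|t|=1$ exactly when they differ by exchanging the two characters, and both identify two origins exactly when the representations $\rho_0$ agree. As $\mathbb{D}$ is compact and the two targets are Hausdorff, it suffices to prove that $\ell$ is continuous.

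Fix one of the discs. Let $\cX^\sigma$ be the non-Steinberg component whose general member has as its subobject an unramified twist of $\omega^{r+1}\eta$, and as its quotient an unramified twist of $\eta$. It contains $\rho_0$, since $\sigma$ is a Serre weight of $\rho_0$, cf. \cite{CEGS} and \cite[\S8.6]{EG}. Let $N\subset\cM(\tA_\sigma)$ be the compact subset where the determinant is $\omega\zeta$. By \ref{satake}(ii), the function $t=T_1/\eta(p)$ defines a continuous surjection $N\to\cM(k[t])$, which is therefore a quotient map. So it is enough to show that its composite with $\ell$ is the continuous map $N\to\oX_2$ of \ref{main}(ii).

On the open subset $t\neq0$ of $\tX^\sigma$, the closed condition $\Hom(\unr(t)\omega^{r+1}\eta,D)\neq0$ holds generically, hence everywhere. If $|t|=1$, the class of $D$ is therefore the direct sum. If $0<|t|<1$, the extension is non-split because $D_\kappa$ is semistable. So the two maps agree where $t\neq0$.

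Let $y$ be a $k$-point of $\tX^\sigma$ with $t=0$ and determinant $\omega\zeta$. Choose a $k[[z]]$-point through $y$ on which $t\neq0$, and twist it by an unramified character congruent to $1$ so that its determinant is $\omega\zeta$. For each $z$-adic absolute value we get a point of type 3, which depends only on the real number $|t|$. As $|t|\to0$ these points converge to the class of $y$, cf. \ref{flow}. Since $\oX_2$ is Hausdorff, the class of $y$ is independent of $y$. By \ref{satake}(iii), one such $y$ lies over $\rho_0$. So all of them do. Hence the closed condition $\Hom(\rho_0,D)\neq0$ holds on the whole locus where $t=0$ and $\det D=\omega\zeta$, and the two maps agree there as well.
\end{proof}

\begin{thebibliography}{GKKSW}

\bibitem[AHH]{AHH} J. Alper, D. Halpern-Leistner, J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem[Ber]{Ber} L. Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).

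\bibitem[Bou]{Bou} N. Bourbaki, \emph{General Topology}, Chapters 1--4.

\bibitem[CEGS]{CEGS} A. Caraiani, M. Emerton, T. Gee, D. Savitt, \emph{Moduli stacks of two-dimensional Galois representations}, arXiv:1908.07019.

\bibitem[Che]{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in: Automorphic forms and Galois representations, vol. 1, Cambridge Univ. Press, 2014.

\bibitem[DEG]{DEG} A. Dotto, M. Emerton, T. Gee, \emph{A categorical $p$-adic Langlands correspondence for $GL_2(\bbQ_p)$}, arXiv:2603.26887.

\bibitem[Dup]{Dup} N. Dupr\'e, \emph{Pro-$p$ Iwahori-Hecke modules in semisimple rank one and singularity categories}, arXiv:2604.11235.

\bibitem[EG]{EG} M. Emerton, T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, Princeton Univ. Press, 2023.

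\bibitem[EGs]{EGs} M. Emerton, T. Gee, \emph{Moduli stacks of $(\varphi,\Gamma)$-modules: a survey}, arXiv:2012.12719.

\bibitem[GKKSW]{GKKSW} A. Guzman, K. Kansal, I. Kountouridis, B. Savoie, X. Wang, \emph{Smoothness of components of the Emerton-Gee stack for $GL_2$}, arXiv:2209.09439.

\bibitem[Har]{Har} U. Hartl, \emph{Period spaces for Hodge structures in equal characteristic}, Ann. of Math. 173 (2011).

\bibitem[Her]{Her} F. Herzig, \emph{A Satake isomorphism in characteristic $p$}, Compos. Math. 147 (2011).

\bibitem[Ked]{Ked} K. Kedlaya, \emph{Slope filtrations for relative Frobenius}, Ast\'erisque 319 (2008).

\bibitem[Kis]{Kis} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in: Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006.

\bibitem[Lan]{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

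\bibitem[Laz]{Laz} M. Lazard, \emph{Les z\'eros des fonctions analytiques d'une variable sur un corps valu\'e complet}, Publ. Math. IH\'ES 14 (1962).

\bibitem[Lee]{Lee} H. Lee, \emph{Spectral mod $p$ Satake isomorphism for $GL_n$}, arXiv:2402.14011.

\bibitem[Liu]{Liu} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem[PS]{PS} C. P\'epin, T. Schmidt, \emph{A semisimple mod $p$ Langlands correspondence in families for $GL_2(\bbQ_p)$}, arXiv:2009.07328.

\bibitem[Rob]{Rob} A. Robinson, \emph{Complete theories}, North-Holland, 1956.

\bibitem[Sch]{Sch} T. Schmidt, \emph{Pro-$p$ Iwahori Hecke algebras and the dual Vinberg monoid}, arXiv:2602.02209.

\bibitem[WE]{WE} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).

\end{thebibliography}

\end{document}
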